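\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\wt{\widetilde}

\begin{document}

\title[A removable intrinsic Lipschitz graph]{A removable intrinsic Lipschitz graph in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\HH$ be the first Heisenberg group. We construct an intrinsic Lipschitz graph in $\HH$, of intrinsic class $C^1$, all of whose compact subsets are removable for Lipschitz harmonic functions. This answers a question of Chousionis, Li and Young.

On the same graph, harmonic measure is singular with respect to surface measure, and the truncated Riesz transforms diverge almost everywhere. All three statements come from a necessary condition in terms of Jones' square function that is valid on every intrinsic Lipschitz graph.
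\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\HH$ be the first Heisenberg group, realized as $\R^3$ with the product
$$(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+xy').$$
The left-invariant fields $X=\partial_x$ and $Y=\partial_y+x\partial_t$ determine the gradient $\nabla=(X,Y)$, the sub-Laplacian $\Delta=X^2+Y^2$, and the Carnot--Carath\'eodory distance $d$. Solutions of $\Delta f=0$ are called harmonic. A compact set $E$ is \emph{removable} if, for each open $U\supset E$, every Lipschitz function on $U$ that is harmonic in $U\setminus E$ is harmonic in $U$.

In this paper we show that a hypersurface can be removable. For $\lambda\in(0,1)$, a \emph{$\lambda$-graph} is a set $\Gamma=\{(\phi(y,t),y,t):(y,t)\in\R^2\}$ such that
\begin{equation}\label{cone}
|x(p)-x(q)|\leq\lambda\, d(p,q)\quad\text{for all }p,q\in\Gamma .
\end{equation}
Up to rotations, these are the intrinsic Lipschitz graphs of Franchi, Serapioni and Serra Cassano \cite{FSS}. The measure $\sigma=\mathcal H^3|_\Gamma$ gives mass comparable to $r^3$ to each ball of radius $r$ centred on $\Gamma$. With $\Phi$ the fundamental solution of $-\Delta$, the maximal Riesz transform on $\Gamma$ is
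$$\mathcal R_*g(q)=\sup_{\eps>0}\Bigl|\int_{d(w,q)>\eps}(\nabla\Phi)(w^{-1}q)\,g(w)\,d\sigma(w)\Bigr|.$$

\begin{thm}\label{main}
For every $\lambda\in(0,1)$ there is a $\lambda$-graph $\Gamma$, which is also an intrinsic $C^1$ surface, with the following properties.
\begin{enumerate}
\item Every compact subset of $\Gamma$ is removable.
\item The harmonic measure of each side of $\Gamma$ is singular with respect to $\sigma$.
\item If $g$ is a bounded Borel function with compact support, then $\mathcal R_*g=\infty$ at $\sigma$-almost every point where $g\neq0$.
\end{enumerate}
\end{thm}

None of this can happen in Euclidean space. There, by the theorems of David--Mattila \cite{DM} and Nazarov--Tolsa--Volberg \cite{NToV}, a compact set of finite surface measure is removable exactly when it is purely unrectifiable. The harmonic measure of a Lipschitz domain is absolutely continuous by Dahlberg's theorem \cite{Dah}.

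The study of removability in $\HH$ was begun by Chousionis--Mattila \cite{CM}. They showed that the critical dimension is $3$ and found totally disconnected removable sets of positive measure; see also \cite{CMT}. Chousionis--F\"assler--Orponen \cite{CFO} proved that subsets of positive measure of intrinsic $C^{1,\alpha}$ graphs are not removable, and F\"assler--Orponen \cite{FO} bounded the Riesz transform under a summability condition on the vertical oscillation. Chousionis--Li--Young \cite{CLY2} then built an intrinsic Lipschitz graph on which the Riesz transform is unbounded in $L^2$. They asked \cite[Question 1.6]{CLY2} whether a subset of positive measure of such a graph can be removable, and they anticipated that principal values might fail to exist. Parts (1) and (3) settle both points.

Part (2) shows that Dahlberg's theorem fails in $\HH$. It is a counterpart of the Kaufman--Wu example for the heat equation \cite{KW}. For positive results on domains invariant under vertical translations, see Orponen--Villa \cite{OV}.

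Much has been learned recently about the geometric consequences of $L^2$ bounds. Hoffman--Jaye \cite{HJ} derive a Carleson estimate for flatness in $\HH$ from the boundedness of all horizontally antisymmetric singular integrals. The Riesz transform alone is treated on parabolic graphs of small slope in \cite{Hof}, and in Euclidean space in higher codimension in the preprint \cite{OAI}. Results of this kind do not directly decide removability. A Lipschitz harmonic function provides a bound for the Riesz transform of a single function, and no bound for the adjoint. In $\R^n$ the antisymmetry of the kernel supplies the missing information, but $\nabla\Phi$ is not antisymmetric.

We therefore work with the harmonic function itself. A \emph{vertical plane} is a set $\{v_1x+v_2y=c\}$ with $(v_1,v_2)\ne0$. For a compact set $F\subset\Gamma$, put
$$\beta_F(q,r)^2=\inf_V\frac1{r^5}\int_{F\cap B(q,r)}\dist(p,V)^2\,d\mathcal H^3(p),$$
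where $V$ runs over the vertical planes. We call $F$ a \emph{Jones set} if
$$\int_0^1\beta_F(q,r)^2\,\frac{dr}r<\infty\quad\text{for $\mathcal H^3$-almost every }q\in F.$$

\begin{thm}\label{general}
Let $\Gamma$ be any intrinsic Lipschitz graph in $\HH$.
\begin{enumerate}
\item A compact subset of $\Gamma$ that is not removable contains a Jones set of positive measure.
\item The absolutely continuous part of the harmonic measure of either side of $\Gamma$ is carried by countably many Jones sets.
\item If $g$ is a bounded Borel function with compact support, then $\sigma$-almost all of $\{g\neq0,\ \mathcal R_*g<\infty\}$ is covered by countably many Jones sets.
\end{enumerate}
\end{thm}

Theorem \ref{main} follows from this and the construction, in Part II, of a graph whose Jones sets are all null. No such graph exists in the higher Heisenberg groups \cite{CLY1}. We do not address the converse of Theorem \ref{general}.

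The plan of the proof of Theorem \ref{general} is taken from the work of Jaye--Nazarov--Reguera--Tolsa \cite{JNRT} on the Wolff energy. They test against Lipschitz functions of mean zero, discard the scales that are dominated by other scales, and show by blow-up that each remaining scale has a large testing coefficient. This plan builds on \cite{JN}, and was adapted to flatness coefficients in \cite{JNT,HJ}.

We apply it to the flux of $\nabla f$ through the graph, one side at a time. The blow-up then yields a solution of the Neumann problem in a half-space, in place of a reflectionless measure. The point is that the roughness of the graph enters the Neumann data only through the fluxes of constant vector fields, and these are bounded functions. The outcome is a square function estimate for $\nabla f$. The use of such estimates to detect flatness is familiar from work on Green's function \cite{HMU,BHMN}. The construction in Part II is a variant of those of Naor--Young \cite{NY} and \cite{CLY2}, arranged to give divergence almost everywhere.

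\part*{Part 0: Preliminaries}

\section{Notation}

We write $B(q,r)$ for open balls and $|E|$ for Lebesgue measure. This measure is invariant under left and right translations, and $|B(q,r)|=cr^4$. The map $\pi(x,y,t)=(x,y)$ is $1$-Lipschitz. For $p=(x,y,t)$ we set
$$p[h]=p\cdot(h,0,0)=(x+h,y,t),\qquad\text{so that }d(p,p[h])=|h|.$$
If $q=(x_0,y_0,t_0)$, then
\begin{equation}\label{metric}
d(p,q)\approx|x-x_0|+|y-y_0|+|t-t_0-x_0(y-y_0)|^{1/2}.
\end{equation}
Harmonicity is preserved by left translations, by the dilations $(rx,ry,r^2t)$, and by the isometric automorphisms that rotate the $(x,y)$-plane.

An \emph{affine} function is one of the form $L=c+v\cdot\pi$. It is harmonic and $\nabla L=v$. If $v\neq0$, then $\dist(p,\{L=0\})=|L(p)|/|v|$. The symbol $\nabla^2f$ stands for the four derivatives $XXf$, $XYf$, $YXf$, $YYf$.

We use the following standard facts; see \cite{BLU}, and \cite{Jer} for the first.
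\begin{itemize}
\item On a ball $B$ of radius $r$, $\int_B|g-g_B|^2\leq Cr^2\int_B|\nabla g|^2$, where $g_B$ is the mean of $g$.
\item Harmonic distributions are smooth, and locally bounded families of harmonic functions are precompact in $C^\infty_{\rm loc}$. If $f$ is harmonic in $B=B(p,r)$, then
$$|\nabla f(p)|\leq\frac Cr\sup_B|f|,\qquad |\nabla f(p)|^2+r^2|\nabla^2f(p)|^2\leq \frac C{r^4}\int_B|\nabla f|^2 .$$
\item If $f\geq0$ is harmonic in $B(p,2r)$, then $\sup_{B(p,r)}f\leq C\inf_{B(p,r)}f$.
\item $\Phi$ is positive, smooth away from $0$, and homogeneous of degree $-2$.
\end{itemize}

Constants $C,c>0$ may change from line to line. Those attached to a $\lambda$-graph may depend on $\lambda$, but they are absolute when $\lambda\leq\frac13$.

\section{A primer on intrinsic Lipschitz graphs}

\subsection{Height and measure}
Let $\Gamma$ be a $\lambda$-graph. Its defining function $\phi$ is continuous by \eqref{cone}. Put $\Omega=\{x>\phi(y,t)\}$, and let $\mu$ be the lift to $\Gamma$ of the measure $dy\,dt$. Left translations and dilations take $\lambda$-graphs to $\lambda$-graphs and respect $\mu$, up to the factor $r^3$. The rotation $(x,y,t)\mapsto(-x,-y,t)$ exchanges the roles of the two sides.

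Each point is uniquely $p=w[h]$ with $w\in\Gamma$, and in these coordinates $dp=d\mu(w)\,dh$. We call $h=h(p)$ the height of $p$. For $q\in\Gamma$, \eqref{cone} gives $|h|\leq d(p,q)+\lambda(d(p,q)+|h|)$. Hence
$$\tfrac{1-\lambda}{1+\lambda}|h(p)|\leq\dist(p,\Gamma)\leq|h(p)|.$$
In particular, if $\lambda\leq\frac13$ and $q\in\Gamma$, then
\begin{equation}\label{box}
B(q,r)\subset\{w[h]:\ w\in\Gamma\cap B(q,3r),\ |h|<2r\}.
\end{equation}
For any $\lambda$, Fubini's theorem shows that $\mu(B(q,r))\approx r^3$ for $q\in\Gamma$. Thus $\mu$ and $\sigma$ are comparable. Also, each side of $\Gamma$ contains a ball of radius $cr$ inside $B(q,r)$.

\subsection{A Poincar\'e inequality}

\begin{lem}\label{poincare}
There is an absolute constant $K\geq 4$ with the following property. Let $\lambda\leq\frac13$, $q\in\Gamma$, and $g\in C^1(\Omega\cap B(q,Kr))$. Then for some number $m$,
$$\int_{\Omega\cap B(q,r)}|g-m|^2\leq C\int_{\Omega\cap B(q,Kr)}h^2|\nabla g|^2 .$$
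If $g$ is continuous up to $\Gamma$, then also
$$\int_{\Gamma\cap B(q,r)}|g-m|^2\,d\mu\leq Cr\int_{\Omega\cap B(q,Kr)}|\nabla g|^2 .$$
\end{lem}

\begin{proof}
We may take $q=0$ and $r=1$. Let $S=\Gamma\cap B(0,3)$. If $w\in S$ and $2\leq k\leq h\leq k+1$, then $d(w[h],0[k])\leq C\sqrt k$ by \eqref{metric}. Fix $k$ so large that these points lie in $W=B(0[k],k/4)$. This ball is contained in $\Omega$, and the height is at least $k/4$ on it. Let $m$ be the mean of $g$ on $W$, and let $K=2k+4$.

For $w\in S$ put $G(h)=g(w[h])-m$, so that $G'(h)=Xg(w[h])$. Hardy's inequality and the fundamental theorem of calculus give
\begin{align*}
\int_0^kG^2\,dh&\leq C\int_k^{k+1}G^2\,dh+C\int_0^{k+1}h^2G'^2\,dh,\\
G(0)^2&\leq C\int_k^{k+1}G^2\,dh+C\int_0^{k+1}G'^2\,dh .
\end{align*}
Integrate over $S$, and use \eqref{box} and the Poincar\'e inequality on $W$.
\end{proof}

\subsection{The flux of a bounded field}

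\begin{lem}\label{flux}
Let $U$ be open, and let $\mathbf v=(v_1,v_2)$ be smooth in $\Omega\cap U$ with $|\mathbf v|\leq1$ and $Xv_1+Yv_2=0$. There is a function $N_{\mathbf v}$ on $\Gamma\cap U$ with $|N_{\mathbf v}|\leq C$ and
$$\int_\Omega\mathbf v\cdot\nabla\psi=\int\psi\,N_{\mathbf v}\,d\mu\quad\text{for all }\psi\in C_0^\infty(U).$$
\end{lem}

\begin{proof}
Let $\eta_\eps=\min\bigl(1,(\eps^{-1}\dist(\cdot,\Gamma)-1)_+\bigr)$. On $\Omega$, the function $\eta_\eps\psi$ is Lipschitz with compact support in $\Omega\cap U$. Therefore
$$\Bigl|\int_\Omega\eta_\eps\,\mathbf v\cdot\nabla\psi\Bigr|=\Bigl|\int_\Omega\psi\,\mathbf v\cdot\nabla\eta_\eps\Bigr|\leq\frac1\eps\int_0^{C\eps}\!\!\int|\psi(w[h])|\,d\mu(w)\,dh .$$
Letting $\eps\to0$ gives $|\int_\Omega\mathbf v\cdot\nabla\psi|\leq C\|\psi\|_{L^1(\mu)}$. The lemma follows by duality.
\end{proof}

\section{Reduction to a square function estimate}

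For a function $f$ on $\Omega$ and a point $q\in\Gamma$, define the \emph{excess}
$$e(q,r)^2=\min_{v\in\R^2}\frac1{r^4}\int_{\Omega\cap B(q,r)}|\nabla f-v|^2 .$$
The minimum is attained at the mean of $\nabla f$. Our main estimate is the following. It assumes nothing about the square function of $\Gamma$ itself.

\begin{prop}\label{square}
There is an absolute constant $\lambda_0\in(0,\frac13]$ with the following property. Let $\Gamma$ be a $\lambda_0$-graph and $q_0\in\Gamma$. If $f$ is harmonic in $\Omega\cap B(q_0,4)$ and $|\nabla f|\leq1$ there, then
$$\int_0^{1/2}\int_{\Gamma\cap B(q_0,1)}e(q,r)^2\,d\mu(q)\,\frac{dr}r\leq C .$$
\end{prop}

In this section we deduce Theorem \ref{general} from Proposition \ref{square}.

\subsection{Where a harmonic function can have a corner}

\begin{prop}\label{corner}
Let $\Gamma$ be an intrinsic Lipschitz graph and $U$ an open set. Let $f\in C(U)$, and suppose that $\nu=\Delta f$ is a signed Radon measure on $U$ carried by $\Gamma$. Write $b\sigma$ for its absolutely continuous part. Then the set
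$$S=\Bigl\{q\in\Gamma\cap U:\ b(q)\neq0,\ \limsup_{p\to q}\frac{|f(p)-f(q)|}{d(p,q)}<\infty\Bigr\}$$
is a countable union of Jones sets and a $\sigma$-null set.
\end{prop}

\begin{proof}
\emph{Step 1: uniform pieces.} Fix a non-negative $\psi\in C_0^\infty(B(0,1))$ equal to $1$ on $B(0,\frac12)$, and let $\psi_{q,r}$ be its translate and dilate adapted to $B(q,r)$. By the differentiation theorem for measures, $|\nu-b(q)\sigma|(B(q,r))=o(r^3)$ at almost every $q$. So $\liminf_{r\to0}r^{-3}|\int\psi_{q,r}\,d\nu|>0$ almost everywhere on $S$.

By the Rademacher theorem of \cite{FSS}, for almost every $q\in\Gamma$ there is a unit vector $\mathbf n(q)$ with $(\pi(p)-\pi(q))\cdot\mathbf n(q)=o(d(p,q))$ as $p\to q$ in $\Gamma$.

Put $\lambda=\lambda_0$. Up to a null set, $S$ is therefore a countable union of compact sets $F$ of the following kind. After a rotation and a dilation, $\diam F<1$, and there is $M$ such that for all $q\in F$ we have $B(q,20)\subset U$ and
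\begin{enumerate}
\item[(a)] $|f(p)-f(q)|\leq M\,d(p,q)$ for $p\in B(q,20)$;
\item[(b)] $|x(p)-x(q)|\leq\frac\lambda2\,d(p,q)$ for $p\in\Gamma\cap B(q,20)$;
\item[(c)] $|\int\psi_{q,r}\,d\nu|\geq r^3/M$ for $r\leq1$.
\end{enumerate}
It remains to show that such an $F$ is a Jones set. Constants may now depend on $M$.

\emph{Step 2: two sawtooth domains.} The functions
$$g_+(p)=\min_{q\in F}\bigl(x(q)+\lambda d(p,q)\bigr),\qquad g_-(p)=\max_{q\in F}\bigl(x(q)-\lambda d(p,q)\bigr)$$
are $\lambda$-Lipschitz. Hence $x-g_\pm$ increases strictly from $-\infty$ to $\infty$ along each line $h\mapsto p[h]$, and the sets $\Gamma_\pm=\{x=g_\pm\}$ are $\lambda$-graphs. Both contain $F$ by (b). Let $\mu_\pm$ be their measures, which agree on $F$. Put $\Omega_+=\{x>g_+\}$ and $\Omega_-=\{x<g_-\}$.

Fix $q_0\in F$ and let $p\in\Omega_+\cap B(q_0,4)$. There is $q\in F$ with $x(p)-x(q)>\lambda s$, where $s=d(p,q)\leq5$. If $p'\in\Gamma\cap B(p,s)$, then (b) gives
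$$\lambda s<d(p,p')+\tfrac\lambda2\bigl(s+d(p,p')\bigr),$$
and so $d(p,p')>\lambda s/3$. Thus $f$ is harmonic in $B(p,\lambda s/3)$, where $|f-f(q)|\leq2Ms$ by (a). It follows that $|\nabla f(p)|\leq C$. The same holds in $\Omega_-\cap B(q_0,4)$.

Let $e_\pm$ be the excess of $f$ in $\Omega_\pm$. By Proposition \ref{square}, for almost every $q\in F$ the function $\eta(r)=e_+(q,Kr)+e_-(q,Kr)$ is square integrable against $dr/r$ near $0$. Fix such a point $q$ which is also a density point of $F$ in $\Gamma_+$. Since $\eta(r)\leq4\eta(r')$ for $r\leq r'\leq2r$, we have $\eta(r)\to0$ as $r\to0$.

\emph{Step 3: two affine functions.} For small $r$, let $v_\pm$ be the mean of $\nabla f$ on $\Omega_\pm\cap B(q,Kr)$, and apply Lemma \ref{poincare} to $f-v_\pm\cdot\pi$. We obtain affine functions $L_\pm$, depending on $r$, with $|\nabla L_\pm|\leq C$ and
\begin{equation}\label{approx}
\frac1{r^6}\int_{\Omega_\pm\cap B(q,r)}|f-L_\pm|^2+\frac1{r^5}\int_{F\cap B(q,r)}|f-L_\pm|^2\,d\mu_+\leq C\eta(r)^2 .
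\end{equation}

We claim that $\liminf_{r\to0}|\nabla L_+-\nabla L_-|>0$. Suppose instead that this difference tends to zero along some sequence of radii, and restrict attention to that sequence. As $\mu_+(F\cap B(q,r))\geq cr^3$, \eqref{approx} provides a point of $B(q,r)$ at which both $f-L_+$ and $f-L_-$ are $o(r)$. Consequently
$$L_+-L_-=o(r)\quad\text{and}\quad|f-L_+|\leq Cr\quad\text{on }B(q,r).$$
If $w\in F$ and $h\neq0$, then $w[h]\in\Omega_+\cup\Omega_-$. So by \eqref{box},
$$|B(q,r)\setminus(\Omega_+\cup\Omega_-)|\leq4r\,\mu_+(B(q,3r)\setminus F)=o(r^4).$$
Together with \eqref{approx}, these facts give $\int_{B(q,r)}|f-L_+|=o(r^5)$. But then
$$\int\psi_{q,r}\,d\nu=\int(f-L_+)\Delta\psi_{q,r}=o(r^3),$$
which contradicts (c). The claim is proved.

For small $r$, the set $V=\{L_+=L_-\}$ is thus a vertical plane, and $\dist(\cdot,V)\leq C_q|L_+-L_-|$. By \eqref{approx}, $\beta_F(q,r)\leq C_q\eta(r)$. Hence $F$ is a Jones set.
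\end{proof}

\subsection{Proof of Theorem \ref{general}}

(1) Let $f$ be Lipschitz in $U\supset E$ and harmonic in $U\setminus E$, but not in $U$. Lemma \ref{flux}, applied to $\nabla f$ on both sides of $\Gamma$, shows that $\Delta f=b\sigma$ with $b$ bounded. The function $b$ vanishes off $E$ and is non-zero on a set of positive measure. Now apply Proposition \ref{corner}.

(2) Let $G\geq0$ be Green's function of $\Omega$ with pole $p_0$, extended by zero. The balls on the other side of $\Gamma$ make every boundary point regular. So $G$ is continuous in $U=\HH\setminus\{p_0\}$, and $\Delta G$ is the harmonic measure $\omega$ there (see \cite{BLU,CG}).

Let $q\in\Gamma$, let $r$ be small, and put $P(p)=\int_{B(q,2r)}\Phi(w^{-1}p)\,d\omega(w)$. Off $\Gamma$, the sum $G+P$ agrees with a non-negative harmonic function on $B(q,2r)$. At the point $q[-r/2]$ we have $G=0$ and $P\leq Cr^{-2}\omega(B(q,2r))$. By Harnack's inequality,
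$$G\leq Cr^{-2}\omega(B(q,2r))\quad\text{on }B(q,r).$$
For $\sigma$-almost every $q$ we have $\omega(B(q,r))=O(r^3)$, and hence $G(p)=O(d(p,q))$ as $p\to q$. Proposition \ref{corner} applies with $f=G$.

(3) The function $f(p)=\int\Phi(w^{-1}p)g(w)\,d\sigma(w)$ is continuous, and $\Delta f=-g\sigma$. Let $q\in\Gamma$ and $r=d(p,q)$. The ball $\{w:d(w,q)\leq2r\}$ contributes at most $Cr\|g\|_\infty$ to $f(p)$ and to $f(q)$. For $w$ outside this ball, integration along a geodesic from $q$ to $p$ gives
$$\bigl|\Phi(w^{-1}p)-\Phi(w^{-1}q)-(\nabla\Phi)(w^{-1}q)\cdot(\pi(p)-\pi(q))\bigr|\leq\frac{Cr^2}{d(w,q)^4}.$$
Therefore $|f(p)-f(q)|\leq r\,\mathcal R_*g(q)+Cr\|g\|_\infty$, and Proposition \ref{corner} applies once more.\qed

\section{The scheme: oscillation coefficients and domination}

We now reduce Proposition \ref{square} to a statement about a single location and scale. Throughout this section $\lambda\leq\frac13$.

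\subsection{Oscillation coefficients}
Let $q\in\Gamma$, and let $N$ be a function on $\Gamma\cap B(q,r)$. Following \cite{JN,JNRT}, we define
$$\Theta_N(q,r)=\sup_\psi\frac1{r^3}\Bigl|\int\psi N\,d\mu\Bigr|,$$
where the supremum is over all $\psi\in C_0^\infty(B(q,r))$ with $|\nabla\psi|\leq1/r$ and $\int\psi\,d\mu=0$. These test functions form a Riesz system. We include the short proof.

\begin{lem}\label{riesz}
For $N\in L^2(\mu)$, $\displaystyle\int_0^\infty\!\!\int\Theta_N(q,r)^2\,d\mu(q)\,\frac{dr}r\leq C\|N\|_{L^2(\mu)}^2$.
\end{lem}

\begin{proof}
For $j\in\mathbb Z$, let $\mathcal B_j$ consist of the balls of radius $2^{j+2}$ centred at the points of a maximal $2^j$-separated subset of $\Gamma$. Suppose that $2^j\leq r\leq2^{j+1}$ and that $q$ is within $2^j$ of the centre of $B\in\mathcal B_j$. Then $\Theta_N(q,r)\leq C\Theta_N(B)$. So it suffices to prove that
$$\sum_j\sum_{B\in\mathcal B_j}|\langle N,\varphi_B\rangle_\mu|^2\leq C\|N\|^2_{L^2(\mu)},\qquad\varphi_B=2^{-3j/2}\psi_B,$$
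for any choice of test functions $\psi_B$ for the balls $B$.

Let $B\in\mathcal B_j$ and $B'\in\mathcal B_i$ with $i\leq j$. Since $\psi_{B'}$ has mean zero, $|\langle\varphi_B,\varphi_{B'}\rangle_\mu|\leq C2^{-5(j-i)/2}$. The ball $B$ meets at most $C2^{3(j-i)}$ balls of $\mathcal B_i$, and $B'$ meets at most $C$ balls of $\mathcal B_j$. Schur's test with the weights $2^{3j/2}$ shows that the Gram matrix of the $\varphi_B$ is bounded on $\ell^2$. This is equivalent to the required inequality.
\end{proof}

For a harmonic function $f$ with $|\nabla f|\leq1$, Lemma \ref{flux} applies to $\nabla f$. It also applies to the constant fields $(1,0)$ and $(0,1)$. We denote the three fluxes by $N_0,N_1,N_2$, and set
$$\Theta=\Theta_{N_0}+\Theta_{N_1}+\Theta_{N_2}.$$

\subsection{Domination}
We measure the failure of $f$ to be affine at the point $q[r]$ by
$$a(q,r)=r\,|\nabla^2f(q[r])|.$$

\begin{defn}
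Let $\eps>0$ and $n\in\mathbb N$. The pair $(q,r)$ is \emph{$(\eps,n)$-dominated} if
$$a(q,r)^2\leq\eps\sum_{j=1}^n2^{-j}e(q,2^jr)^2 .$$
\end{defn}

The excess in a ball sees all the smaller scales inside it. This one condition therefore plays the part of both the upward and the downward domination in \cite{JNRT}. Part I is devoted to the following statement.

\begin{prop}\label{goal}
For every $\eps>0$ there is an integer $n\geq2$ with the following property. Let $\Gamma$ be a $2^{-n}$-graph and $q\in\Gamma$. Let $f$ be harmonic in $\Omega\cap B(q,2^nr)$, with $|\nabla f|\leq1$ there. If $(q,r)$ is not $(\eps,n)$-dominated, then
$$\Theta(q,2^nr)\geq2^{-5n}a(q,r).$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{square}, assuming Proposition \ref{goal}]
Both $a(q,r)$ and $e(q,r)$ are bounded by $C$ for $q\in\Gamma\cap B(q_0,3)$ and $r\leq\frac12$. Let $\zeta=\min(1,(2-d(\cdot,q_0))_+)$. For $0<\tau\leq\frac12$, put
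$$I_a=\int_0^{1/2}\!\!\int\zeta\,a^2\,d\mu\;r^\tau\frac{dr}r,\qquad I_e=\int_0^{1/2}\!\!\int\zeta\,e^2\,d\mu\;r^\tau\frac{dr}r .$$
The factor $r^\tau$ makes both integrals finite. No constant below depends on $\tau$.

We first show that
\begin{equation}\label{ea}
I_e\leq C_1(I_a+1)
\end{equation}
with an absolute constant $C_1$. The radii $r>\frac1{4K}$ contribute at most $C$ to $I_e$. For smaller $r$, apply Lemma \ref{poincare} to $Xf$ and $Yf$, and use \eqref{box}:
$$e(q,r)^2\leq\frac C{r^4}\int_0^{2Kr}\!\!\int_{B(q,3Kr)}a(w,h)^2\,d\mu(w)\,dh .$$
Multiply by $\zeta(q)$, note that $\zeta(q)\leq\zeta(w)+3Kr$ in the integral, and integrate over $q\in\Gamma\cap B(q_0,2)$ and $r$. The term $3Kr$ contributes at most $C$, because $a$ is bounded. By Fubini's theorem, the term $\zeta(w)$ contributes at most
$$C\int_0^{1/2}\!\!\int\zeta(w)a(w,h)^2\Bigl[\int_{h/2K}^\infty r^{\tau-2}\,dr\Bigr]d\mu(w)\,dh\leq CI_a .$$
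This proves \eqref{ea}.

Now take $\eps=\frac1{2C_1}$, let $n$ be given by Proposition \ref{goal}, and set $\lambda_0=2^{-n}$. For $q\in\Gamma\cap B(q_0,2)$ and $r\leq2^{-n-1}$, whether or not $(q,r)$ is dominated, we have
$$a(q,r)^2\leq2^{10n}\,\Theta(q,2^nr)^2+\eps\sum_{j=1}^n2^{-j}e(q,2^jr)^2 .$$
Integrate this, applying Lemma \ref{riesz} to the bounded functions $N_i\chi_{B(q_0,3)}$. The radii $r>2^{-n-1}$ contribute at most $C$ to $I_a$, so we find that $I_a\leq C+\eps I_e$. With \eqref{ea}, this gives $I_e\leq C+\frac12I_e$. Hence $I_e\leq2C$, and we let $\tau\to0$.
\end{proof}

\part*{Part I: The scales that are not dominated}

\section{The blow-up}

Write $\HH_+=\{x>0\}$ and $B_R^+=B(0,R)\cap\HH_+$. By a \emph{Neumann solution} we mean a function $u\in C^\infty(\HH_+)$ such that $\nabla u\in L^2(B_R^+)$ for every $R$ and
$$\int_{\HH_+}\nabla u\cdot\nabla\psi=0\quad\text{for all }\psi\in C_0^\infty(\HH).$$

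\begin{lem}\label{blowup}
If Proposition \ref{goal} fails, then there is a Neumann solution $u$ that is not affine and satisfies
\begin{equation}\label{growth}
\int_{B_R^+}|\nabla u|^2\leq CR^5\quad\text{for all }R\geq1 .
\end{equation}
\end{lem}

\begin{proof}
Suppose that the proposition fails for some $\eps$, on which the constants in this proof may depend. For each $n\geq2$ there is a counterexample, which we normalize so that $q=0$ and $r=1$. Thus we have a $2^{-n}$-graph $\Gamma_n$ through $0$ and a function $f_n$ for which $a_n=|\nabla^2f_n(1,0,0)|$ is positive and
\begin{equation}\label{counter}
e_n(0,2^j)^2\leq\frac{2^j}{\eps}a_n^2\quad(1\leq j\leq n),\qquad\Theta_n(0,2^n)\leq2^{-5n}a_n .
\end{equation}

Let $v_{n,j}$ be the mean of $\nabla f_n$ on $\Omega_n\cap B(0,2^j)$. This set has measure comparable to $2^{4j}$, so $|v_{n,j+1}-v_{n,j}|\leq C2^{j/2}a_n$ for $j<n$. Let $L_n$ be the affine function with $\nabla L_n=v_{n,1}$ that agrees with $f_n$ at $(1,0,0)$. Put $u_n=(f_n-L_n)/a_n$. Then
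\begin{equation}\label{ngrowth}
\int_{\Omega_n\cap B(0,R)}|\nabla u_n|^2\leq CR^5\quad\text{for }1\leq R\leq2^n .
\end{equation}

By \eqref{cone}, the functions $\phi_n$ defining the graphs tend to zero locally uniformly. Each compact subset of $\HH_+$ therefore lies in $\Omega_n$ for large $n$. By \eqref{ngrowth} and the interior estimates, $\nabla u_n$ is locally uniformly bounded in $\HH_+$. So is $u_n$, since it vanishes at $(1,0,0)$.

Along a subsequence, $u_n$ converges in $C^\infty_{\rm loc}(\HH_+)$ to a function $u$ with $|\nabla^2u(1,0,0)|=1$. Fatou's lemma gives \eqref{growth}. The fields $\chi_{\Omega_n}\nabla u_n$ are bounded in $L^2$ on each ball and converge almost everywhere. Hence they converge weakly in $L^2_{\rm loc}(\HH)$ to $\chi_{\HH_+}\nabla u$.

It remains to find the boundary condition. For $\psi\in C_0^\infty(\HH)$, write $\ell(\psi)=\iint\psi(0,y,t)\,dy\,dt$, and fix $\psi_0$ with $\ell(\psi_0)=1$. Suppose that $\ell(\psi)=0$. Since $\phi_n\to0$, there are numbers $c_n\to0$ such that $\psi_n=\psi-c_n\psi_0$ has mean zero with respect to $\mu_n$. Write $v_{n,1}=(v_n',v_n'')$, a vector of length at most $1$. By Lemma \ref{flux},
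$$a_n\int_{\Omega_n}\nabla u_n\cdot\nabla\psi_n=\int\psi_n\,(N_0-v_n'N_1-v_n''N_2)\,d\mu_n .$$
For large $n$, the function $\psi_n/(C_\psi2^n)$ is a test function for $B(0,2^n)$. By \eqref{counter}, the right hand side is thus at most $C_\psi2^{4n}\Theta_n(0,2^n)\leq C_\psi2^{-n}a_n$ in absolute value. In the limit, $\int_{\HH_+}\nabla u\cdot\nabla\psi=0$.

Consequently there is a constant $b$ such that $\int_{\HH_+}\nabla u\cdot\nabla\psi=-b\,\ell(\psi)$ for every $\psi\in C_0^\infty(\HH)$. Since $\int_{\HH_+}X\psi=-\ell(\psi)$, the function $u-bx$ has all the required properties.
\end{proof}

\section{The blow-up limit cannot exist}

The next lemma contradicts the conclusion of Lemma \ref{blowup}. It therefore completes the proofs of Propositions \ref{goal} and \ref{square}, and of Theorem \ref{general}.

\begin{lem}
A Neumann solution that satisfies \eqref{growth} is affine.
\end{lem}

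\begin{proof}
Write $\|\cdot\|_R$ for the norm of $L^2(B_R^+)$. We begin with two inequalities valid for any Neumann solution $w$ and $R\geq1$.

By Lemma \ref{poincare}, $\|w\|_R<\infty$. The left translates $w_\eps(p)=w((\eps,0,0)p)$ are smooth up to $\{x=0\}$, and $\|w_\eps-w\|_R+\|\nabla w_\eps-\nabla w\|_R\to0$. So we may test the equation with $\eta^2w$, where $\eta$ is a smooth cut-off. This gives the Caccioppoli inequality
\begin{equation}\label{cacc}
\|\nabla w\|_R\leq CR^{-1}\|w\|_{2R}.
\end{equation}

For $0<s\leq1$, let $D_sw(x,y,t)=w(x,y,t+s^2)-w(x,y,t)$. This is again a Neumann solution. Flowing for time $s$ along $X$, $Y$, $-X$, $-Y$ in turn takes $(x,y,t)$ to $(x,y,t+s^2)$ without leaving $\HH_+$. The flows preserve Lebesgue measure, so
\begin{equation}\label{vert}
\|D_sw\|_R\leq4\|\nabla w\|_{R+4}.
\end{equation}

Now let $u$ satisfy \eqref{growth}. Using \eqref{vert} and \eqref{cacc} alternately, we obtain
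$$\|D_s^ju\|_R^2\leq C_jR^{7-2j}\quad\text{for }j\geq1 .$$
Taking $j=4$ and $R\to\infty$ shows that $D_s^4u=0$ for all $s$. Hence $u$ is a polynomial in $t$, of some degree $j\leq3$.

A Neumann solution that does not depend on $t$ is a weak solution of the classical Neumann problem in the half-plane, as one sees by testing with $\psi_1(x,y)\psi_2(t)$. Its even reflection is harmonic in $\R^2$.

If $j\geq1$, this applies to $D_1^ju=\partial_t^ju$, whose mean square over the disc of radius $R$ is at most $CR^{3-2j}$. By Liouville's theorem, $j=1$ and $\partial_tu$ is constant. In all cases, then, $u=ct+u_0(x,y)$.

The function $t$ is a Neumann solution, because $\nabla t=(0,x)$. Hence so is $u_0$, and it extends to a harmonic function on $\R^2$ that is even in $x$. By \eqref{growth}, the mean square of $\partial_xu_0=Xu$ over the disc of radius $R$ is $O(R)$. So $\partial_xu_0$ is constant, and being odd in $x$, it is zero. Thus $u_0=c_0+c_1y$ and $Yu=c_1+cx$. Finally, \eqref{growth} forces $c=0$.
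\end{proof}

\part*{Part II: A graph whose Jones sets are null}

\section{Adding one oscillation}

For $\phi\in C_0^\infty(\R^2)$, the slope of the graph is measured by
$$\kappa(\phi)=\phi_y+\phi\,\phi_t .$$
We shall add to $\phi$ an oscillation in $t$ that produces a flatness coefficient of size $\alpha$, but changes $\kappa$ only by an oscillating term of size $\alpha^2$. The slope can then stay small while the square function diverges, because $\sum\alpha_j^4$ can be small when $\sum\alpha_j^2$ is large.

A \emph{characteristic} is a solution of $\gamma'(y)=\phi(y,\gamma(y))$. Characteristics exist for all $y$, do not cross, and satisfy $\gamma''(y)=\kappa(\phi)(y,\gamma(y))$. The following fact is well known (compare \cite{ASV}).

\begin{lem}\label{slope}
If $|\kappa(\phi)|\leq\theta\leq1$, then $|x(p)-x(q)|\leq C\sqrt\theta\,d(p,q)$ for all $p,q$ on the graph of $\phi$.
\end{lem}

\begin{proof}
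Let $q=(x_0,y_0,t_0)$, $p=(x,y,t)$, and $r=d(p,q)$. Let $\gamma$ and $\wt\gamma$ be the characteristics through $(y_0,t_0)$ and $(y,t)$. Taylor's formula and \eqref{metric} give $|\gamma'(y)-x_0|\leq\theta r$ and $|t-\gamma(y)|\leq Cr^2$.

The difference $D=\wt\gamma-\gamma$ does not change sign on $\R$, and $|D''|\leq2\theta$. Therefore $D'^2\leq4\theta|D|$. Evaluating at $y$, we get $|x-\gamma'(y)|\leq C\sqrt\theta\,r$.
\end{proof}

Let $\xi(y,t)$ be the value at $0$ of the characteristic through $(y,t)$. This is a smooth function with $\xi_y+\phi\,\xi_t=0$ and $\xi_t>0$. Given $\alpha\in C_0^\infty(\R^2)$ and a large number $\rho$, define
$$\psi_\rho=\frac{\alpha}{\rho\sqrt{\xi_t}}\,\sin(\rho^2\xi),\qquad r_\rho=\frac1\rho\sqrt{\frac{2\pi}{\xi_t}} .$$

\begin{lem}\label{step}
There are absolute constants $\lambda_1>0$ and $C_0$ such that the following holds. Fix $\phi$, $\alpha$, and $\alpha_0\in(0,1]$, and let $\rho\to\infty$.
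\begin{enumerate}
\item We have $\kappa(\phi+\psi_\rho)=\kappa(\phi)+\frac12\alpha^2\sin(2\rho^2\xi)+O(\rho^{-1})$ uniformly, with an error that vanishes off the support of $\alpha$. Moreover, $\alpha^2\sin(2\rho^2\xi)\to0$ weakly in $L^2(\R^2)$.
\item Let $\rho$ be large enough. Suppose that $\wt\phi$ defines a $\lambda_1$-graph with measure $\wt\mu$, and that $\|\wt\phi-\phi-\psi_\rho\|_\infty\leq\rho^{-2}$. Let $q$ be the point of this graph over a point $z_0$ with $\alpha(z_0)=\alpha_0$, and let $r=r_\rho(z_0)$. Then for every vertical plane $V$,
$$\wt\mu\bigl(\{p\in B(q,C_0r):\ \dist(p,V)\geq\alpha_0r/25\}\bigr)\geq r^3 .$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) With $\psi=\psi_\rho$,
$$\kappa(\phi+\psi)-\kappa(\phi)=(\partial_y+\phi\,\partial_t)\psi+\phi_t\psi+\psi\psi_t .$$
The first two terms are $O(\rho^{-1})$, since $\partial_y+\phi\,\partial_t$ annihilates $\xi$. The last term equals $\alpha^2\sin(\rho^2\xi)\cos(\rho^2\xi)+O(\rho^{-2})$. The weak convergence is the Riemann--Lebesgue lemma in the coordinates $(y,\xi)$.

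(2) Write $q=(x_0,y_0,t_0)$, and consider the parallelogram
$$P=\{(y,t):\ |y-y_0|\leq r,\ \ 0\leq t-t_0-x_0(y-y_0)\leq r^2\},$$
of area $2r^3$. If $p=(x,y,t)$ is the point of the graph over $(y,t)\in P$, then $d(p,q)\leq|x-x_0|+Cr$ by \eqref{metric}. With $C_0$ large and $\lambda_1$ small, \eqref{cone} now gives $p\in B(q,C_0r)$ and $|x-x_0|\leq r/10$.

Fix $y$, and let $[t_1,t_1+r^2]$ be the corresponding slice of $P$. All of $P$ lies within Euclidean distance $O(\rho^{-1})$ of $z_0$. So for $0\leq\tau\leq1$,
$$\wt\phi(y,t_1+r^2\tau)=\phi(y,t_1)+\frac{\alpha_0r}{\sqrt{2\pi}}\sin\bigl(\rho^2\xi(y,t_1)+2\pi\tau\bigr)+O(\rho^{-2}),$$
uniformly in $z_0$ and $y$. A sine differs from any given constant by at least $\frac14$ on at least half of a period. Hence, when $\rho$ is large, for every $c\in\R$ we have $|\wt\phi(y,\cdot)-c|\geq\alpha_0r/11$ on at least half of the slice.

Let $V=\{v_1x+v_2y=c\}$ with $v_1^2+v_2^2=1$. If $|v_1|\geq\frac12$, we have just shown that $\dist(p,V)\geq\alpha_0r/22$ over half of each slice. If $|v_1|<\frac12$, then $\dist(p,V)\geq\frac45|y-y_*|-\frac r{20}$ for a suitable $y_*$. This exceeds $r/25$ when $|y-y_*|\geq r/2$, and so over at least half of $P$.
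\end{proof}

\section{The iteration}

Together with Theorem \ref{general}, the following proposition proves Theorem \ref{main}.

\begin{prop}
For every $\lambda\in(0,1)$ there is a $\lambda$-graph, which is also an intrinsic $C^1$ surface, whose Jones sets all have measure zero.
\end{prop}

\begin{proof}
We may assume that $\lambda\leq\lambda_1$. Choose $\theta\in(0,1]$ so small that the constant $C\sqrt\theta$ in Lemma \ref{slope} is at most $\lambda$. Fix a smooth function $\vartheta:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes off $(-2,2)$. Let $S_m=[-m,m]^2$. Starting from the zero function, we carry out stages $m=1,2,\dots$, each made of finitely many steps.

\emph{The $m$-th stage.} Put $\delta=2^{-m-2}\theta$, and choose an integer $J\geq1/\delta$ with $2|S_{m+1}|/(J\delta^2)\leq2^{-m}$. Let $\chi$ be smooth and supported in $S_{m+1}$, with $0\leq\chi\leq1$ and $\chi=1$ on $S_m$. Let $\phi^0\in C_0^\infty(\R^2)$ be the function produced by the earlier stages.

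For $j=1,\dots,J$, we define $\phi^j$ and $k_j=\kappa(\phi^j)-\kappa(\phi^0)$ inductively, with $k_0=0$. Apply Lemma \ref{step} to $\phi^{j-1}$ with
$$\alpha=\alpha_j=J^{-1/2}\chi\,\vartheta(k_{j-1}/\delta),\qquad\alpha_0=J^{-1/2},$$
and set $\phi^j=\phi^{j-1}+\psi_\rho$. We take $\rho$ so large that:
\begin{itemize}
\item part (2) of Lemma \ref{step} applies, and the error in part (1) is at most $J^{-2}$;
\item $\|k_j\|_{L^2}^2\leq\|k_{j-1}\|_{L^2}^2+|S_{m+1}|J^{-2}$;
\item $\rho\geq2\rho'$ and $\|\psi_\rho\|_\infty\leq\frac12(\rho')^{-2}$, where $\rho'$ is the frequency used in the preceding step;
\item on $S_{m+1}$, the function $r_\rho$ is less than half of the corresponding function of every earlier step.
\end{itemize}
The last two requirements are void at the very first step. The second can be met because the main term of $k_j-k_{j-1}$ is bounded by $\frac1{2J}$, is supported in $S_{m+1}$, and tends weakly to zero.

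Since $\alpha_j=0$ wherever $|k_{j-1}|\geq2\delta$, induction gives
\begin{equation}\label{kbound}
|k_j|\leq2\delta+\frac1{2J}+\frac j{J^2}\leq4\delta=2^{-m}\theta .
\end{equation}
Also $\|k_j\|_{L^2}^2\leq|S_{m+1}|/J$, so each set $\{|k_{j-1}|>\delta\}$ has area at most $|S_{m+1}|/(J\delta^2)$. Let $Z_m$ be the set of points that lie in more than $J/2$ of these $J$ sets. By Chebyshev's inequality, $|Z_m|\leq2^{-m}$. By construction,
\begin{equation}\label{often}
\text{if }z\in S_m\setminus Z_m,\text{ then }\alpha_j(z)=J^{-1/2}\text{ for at least }J/2\text{ values of }j .
\end{equation}

\emph{The limit graph.} The functions we have built converge uniformly to a function $\phi$. By the third requirement, $\phi$ is within $\rho^{-2}$ of the function obtained at the step with frequency $\rho$. By \eqref{kbound}, all of these functions have $|\kappa|\leq\theta$. So Lemma \ref{slope} shows that the graph $\Gamma$ of $\phi$ is a $\lambda$-graph.

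The bound \eqref{kbound} also shows that their slopes $\kappa$ converge uniformly. By a theorem of Ambrosio, Serra Cassano and Vittone \cite{ASV}, a locally uniform limit of smooth functions with locally uniformly convergent slopes defines an intrinsic $C^1$ surface. That is, $\Gamma$ is locally a level set of a function whose gradient $\nabla$ is continuous and non-zero.

\emph{Divergence.} Let $F\subset\Gamma$ be compact with $\mu(F)>0$. By the Borel--Cantelli lemma, almost every $q\in F$ is a density point of $F$ that lies over a point $z$ with $z\in S_m\setminus Z_m$ for all large $m$. Fix such a point $q$.

Consider a late stage $m$, and a step of it with $\alpha_j(z)=J^{-1/2}$. Let $r=r_\rho(z)$. Since $r$ is small, $\mu(B(q,C_0r)\setminus F)\leq r^3/2$. Part (2) of Lemma \ref{step} then gives
$$\beta_F(q,s)^2\geq\frac cJ\quad\text{for }C_0r\leq s\leq2C_0r .$$
These intervals are disjoint for different steps, by the fourth requirement. In view of \eqref{often}, every late stage contributes at least $\frac c2\log2$ to $\int_0^1\beta_F(q,s)^2\,\frac{ds}s$. The integral is therefore infinite, and $F$ is not a Jones set.
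\end{proof}

\begin{thebibliography}{BHMN}

\bibitem[ASV]{ASV} L. Ambrosio, F. Serra Cassano, and D. Vittone, \emph{Intrinsic regular hypersurfaces in Heisenberg groups}, J. Geom. Anal. 16 (2006).

\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli, and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem[BHMN]{BHMN} S. Bortz, S. Hofmann, J. M. Martell, and K. Nystr\"om, \emph{Solvability of the $L^p$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph}, Invent. Math. 239 (2025).

\bibitem[CG]{CG} L. Capogna and N. Garofalo, \emph{Boundary behavior of nonnegative solutions of subelliptic equations in NTA domains for Carnot--Carath\'eodory metrics}, J. Fourier Anal. Appl. 4 (1998).

\bibitem[CFO]{CFO} V. Chousionis, K. F\"assler, and T. Orponen, \emph{Boundedness of singular integrals on $C^{1,\alpha}$ intrinsic graphs in the Heisenberg group}, Adv. Math. 354 (2019).

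\bibitem[CLY1]{CLY1} V. Chousionis, S. Li, and R. Young, \emph{The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups}, J. Reine Angew. Math. 784 (2022).

\bibitem[CLY2]{CLY2} V. Chousionis, S. Li, and R. Young, \emph{The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group}, arXiv:2207.03013.

\bibitem[CMT]{CMT} V. Chousionis, V. Magnani, and J. T. Tyson, \emph{Removable sets for Lipschitz harmonic functions on Carnot groups}, Calc. Var. Partial Differential Equations 53 (2015).

\bibitem[CM]{CM} V. Chousionis and P. Mattila, \emph{Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups}, J. Reine Angew. Math. 691 (2014).

\bibitem[Dah]{Dah} B. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. 65 (1977).

\bibitem[DM]{DM} G. David and P. Mattila, \emph{Removable sets for Lipschitz harmonic functions in the plane}, Rev. Mat. Iberoamericana 16 (2000).

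\bibitem[FO]{FO} K. F\"assler and T. Orponen, \emph{Riesz transform and vertical oscillation in the Heisenberg group}, Anal. PDE 16 (2023).

\bibitem[FSS]{FSS} B. Franchi, R. Serapioni, and F. Serra Cassano, \emph{Differentiability of intrinsic Lipschitz functions within Heisenberg groups}, J. Geom. Anal. 21 (2011).

\bibitem[Hof]{Hof} J. Hoffman, \emph{Riesz transform bounds imply parabolic uniform rectifiability of graphs}, arXiv:2610.32534.

\bibitem[HJ]{HJ} J. Hoffman and B. Jaye, \emph{On singular integrals and quantitative rectifiability in parabolic space and the Heisenberg group}, arXiv:2510.26934.

\bibitem[HMU]{HMU} S. Hofmann, J. M. Martell, and I. Uriarte-Tuero, \emph{Uniform rectifiability and harmonic measure II}, Duke Math. J. 163 (2014).

\bibitem[JN]{JN} B. Jaye and F. Nazarov, \emph{Reflectionless measures for Calder\'on--Zygmund operators II: Wolff potentials and rectifiability}, arXiv:1507.08329.

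\bibitem[JNRT]{JNRT} B. Jaye, F. Nazarov, M. C. Reguera, and X. Tolsa, \emph{The Riesz transform of codimension smaller than one and the Wolff energy}, Mem. Amer. Math. Soc. 266 (2020).

\bibitem[JNT]{JNT} B. Jaye, F. Nazarov, and X. Tolsa, \emph{The measures with an associated square function operator bounded in $L^2$}, Adv. Math. 339 (2018).

\bibitem[Jer]{Jer} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

\bibitem[KW]{KW} R. Kaufman and J.-M. Wu, \emph{Parabolic measure on domains of class $\mathrm{Lip}\,\frac12$}, Compositio Math. 65 (1988).

\bibitem[NY]{NY} A. Naor and R. Young, \emph{Foliated corona decompositions}, Acta Math. 229 (2022).

\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa, and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014).

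\bibitem[OAI]{OAI} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher codimension}, preprint, September 2026.

\bibitem[OV]{OV} T. Orponen and M. Villa, \emph{Sub-elliptic boundary value problems in flag domains}, Adv. Calc. Var. 16 (2023).

\end{thebibliography}

\end{document}
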